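\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\W}{\mathcal W}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Cc}{\mathcal C}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\set}[1]{\left\{#1\right\}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\title[Internal solitary waves in a deep fluid]{Internal solitary waves of every supercritical speed in a deep two-layer fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{76B25, 76B55, 35R35, 35J20}
\keywords{internal solitary waves, infinite depth, large amplitude, two-phase free boundary problems, nondegeneracy, Nehari manifold}

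\begin{document}

\begin{abstract}
Solitary waves on the interface between a layer of light fluid and an infinitely deep heavier fluid are known to exist at small amplitude, near the Benjamin--Ono limit. We show that they exist at every speed above the long wave speed, and that their amplitude grows like the square of the speed. At no other speed is there a wave that displaces the interface only toward the deep fluid. The waves are higher critical points of a discontinuous functional. We obtain them by minimizing on a Nehari-type manifold defined by dilating the deep half of the flow. Projection onto this manifold makes local comparisons possible, and these give nondegeneracy and an analytic interface. A symmetrization in four dimensions shows that the interface is a graph.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

For stratified fluids of finite depth there is a well developed theory of large solitary waves (see, e.g., \cite{Turner,BBT,AT,CWW,Sinambela} and the survey \cite{Survey}). Much less is known when one layer is infinitely deep. Consider a layer of density $\rho_1$ and thickness $h$ under a rigid lid, resting on a deep fluid of density $\rho_2>\rho_1$. Both fluids are ideal and irrotational, and there is no surface tension. Infinitesimal long waves travel with the speed $c_0$ given by
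\[
c_0^2=gh\,(\rho_2-\rho_1)/\rho_1 .
\]
Take $h$ as the unit of length, and measure $y$ from the undisturbed interface into the deep fluid. A steady wave of speed $c$ is described by an interface $\Gamma=\set{y=\eta(x)}$ in $\Pi=\R\times(-1,\infty)$ and a stream function $u$ such that
\begin{equation}\label{problem}
\left\{\begin{aligned}
\Delta u&=0 &&\text{in }\Pi\setminus\Gamma\\
u&=0 &&\text{on }\Gamma\\
a^2\big(|\nabla u^+|^2-1\big)-\big(|\nabla u^-|^2-1\big)&=2\gamma\eta &&\text{on }\Gamma\\
u&=-1 &&\text{on }\set{y=-1}.
\end{aligned}\right.
\end{equation}
Here $\nabla u^+$ and $\nabla u^-$ are the limits from $y>\eta(x)$ and $y<\eta(x)$, and
\[
a^2=\rho_2/\rho_1,\qquad \gamma=c_0^2/c^2 .
\]
We allow every $a\ge1$. The value $a=1$ is the Boussinesq approximation.

\begin{definition}\label{def:wave}
A solitary wave is a solution $(\eta,u)$ of \eqref{problem} such that $\eta\in C^2(\R)$, $\eta>-1$, $\eta\not\equiv0$, $\eta(x)\to0$ as $|x|\to\infty$, $u$ is $C^2$ up to the boundary on each side of $\Gamma$, and $\nabla(u-y)\in L^2(\Pi)$.
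\end{definition}

The study of solitary waves in deep fluids began in 1967 with Benjamin \cite{Benjamin} and Davis and Acrivos \cite{DA}, and led to the Benjamin--Ono equation \cite{Ono}. Exact waves close to the soliton of that equation, with $c$ slightly larger than $c_0$, were constructed by Amick \cite{Amick} and Sun \cite{Sun}. Pullin and Grimshaw \cite{PG} computed interfacial solitary waves whose amplitude, in the Boussinesq case, appears to be unlimited. For smooth stratifications, where there is no free boundary, see also \cite{TCK}. As far as we know, there has been no existence theorem for \eqref{problem} outside the small amplitude regime.

Here we treat all speeds. In terms of the displacement $\zeta=y-u$ of the streamlines, nonnegative solutions are formally critical points of
\[
J(\zeta)=\frac12\int_\Pi\rho\,|\nabla\zeta|^2-\gamma\int_{\set{\zeta\ge y>0}}y,
\qquad
\rho=\begin{cases}1&\text{where }\zeta\ge y\\ a^2&\text{where }\zeta<y.\end{cases}
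\]
This functional is discontinuous and unbounded below, so the regularity theory of Alt, Caffarelli and Friedman \cite{ACF} for minimizers does not apply as it stands.

Our starting point is an idea of Jerison and Perera \cite{JP}. For a superlinear two-phase problem from plasma physics, they showed that the mountain pass solution minimizes the energy on a Nehari-type manifold. A competitor that differs from the solution in a small ball can be projected back to the manifold at a negligible cost, and this yields nondegeneracy. Their manifold comes from multiplying one phase by a constant, which is not suited to $J$. We dilate the flow in the half-plane $y>0$ instead, and keep the thickness of the other layer fixed. Along the resulting curves $J$ has at most one critical point. The maxima form a set $\M$, defined in Section \ref{sec:manifold}, on which we minimize.

We prove the following.

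\begin{theorem}\label{main}
Let $a\ge1$ and $\gamma>0$.

a) If $\gamma\ge1$, there is no solitary wave with $\eta\ge0$.

b) If $\gamma<1$, there is a solitary wave such that $y-u$ minimizes $J$ on $\M$. Its profile $\eta$ is real analytic, even and positive, and $\eta'(x)<0$ for $x>0$.

c) This wave satisfies $\eta(0)>1/(2\gamma)-1$. If $\gamma\le1/2$, then also $\eta(0)\le C/\gamma$, where $C$ depends only on $a$.

d) If $a>1$, then for this wave $\nabla u\to(0,1)$ uniformly at infinity, and $\eta'\to0$.
\end{theorem}

\begin{corollary}\label{cor}
For any densities $\rho_2>\rho_1>0$, and also in the Boussinesq approximation, a solitary wave of speed $c>0$ that displaces the interface only toward the deep fluid exists if and only if $c>c_0$. There are such waves, with analytic graphs as profiles, of arbitrarily large amplitude.
\end{corollary}

Regularity alone would not be enough here. Gravity enters $J$ with a sign that favors moving light fluid away from the lid, and a minimizer on $\M$ might contain detached pockets of it. Ordinary monotone rearrangement in $y$ does not exclude them, since it lowers the potential term. We rearrange $\zeta/y$ as a function on $\R\times\R^3$. This lowers the kinetic term, raises the potential term, and preserves the trace on $y=0$. The passage to higher dimensions is borrowed from the theory of vortex rings and pairs (Ni \cite{Ni}, Burton \cite{Burton}). Constraints defined by dilation are familiar for semilinear equations (see, e.g., Mari\c{s} \cite{Maris}). A different min-max approach, for periodic surface waves, is due to Kriventsov and Weiss \cite{KW}.

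Section \ref{sec:manifold} introduces $\M$, and Section \ref{sec:limit} produces a minimizer with two monotonicity properties. Local comparisons and nondegeneracy are the subject of Section \ref{sec:nondeg}. In Section \ref{sec:classical} we show that the minimizer solves \eqref{problem} classically. Section \ref{sec:final} completes the proof of Theorem \ref{main} and lists some questions left open. Until that section we assume $0<\gamma<1$.

\section{Dilations and a Nehari-type manifold}\label{sec:manifold}

Let $H=\R\times(0,\infty)$ and $\Sigma=\R\times(-1,0)$, and write $\norm{\cdot}$ for the norm of $L^2(\R)$. Let $\Y$ be the set of nonnegative $\zeta\in H^1_{\rm loc}(\overline H)$ with $\nabla\zeta\in L^2(H)$ whose trace $f=\zeta(\cdot,0)$ lies in $L^2(\R)$. Then $f\in H^{1/2}(\R)$. For $\lambda>0$, set
\[
S_\lambda(f)=\frac12\int_\R|\xi|\coth(|\xi|/\lambda)\,|\hat f(\xi)|^2\,d\xi,
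\]
where $\hat f$ is the unitary Fourier transform. This is the minimum of $\frac12\int|\nabla\phi|^2$ over the strip $\R\times(-1/\lambda,0)$, among functions equal to $f$ on the top and to $0$ on the bottom. The minimizer is harmonic, and positive unless $f=0$. We always extend $\zeta\in\Y$ to $\Sigma$ by the minimizer for $\lambda=1$. With
\[
D(\zeta)=\set{(x,y)\in H:\zeta\ge y},\qquad K(\zeta)=\frac12\int_H\rho\,|\nabla\zeta|^2,\qquad V(\zeta)=\gamma\int_{D(\zeta)}y,
\]
we then have $J(\zeta)=K(\zeta)+S_1(f)-V(\zeta)$.

Define $\zeta^\lambda\in\Y$ by $\zeta^\lambda(x,y)=\lambda\,\zeta(x/\lambda,y/\lambda)$ in $H$. If $V(\zeta)<\infty$, then
\begin{equation}\label{fiber}
j_\zeta(\lambda):=J(\zeta^\lambda)=\lambda^2\big(K+S_\lambda(f)\big)-\lambda^3V=\lambda^2\big(K+T_\lambda(f)\big)-\lambda^3N,
\end{equation}
where
\[
N=N(\zeta)=V(\zeta)-\frac12\norm f^2,\qquad T_\lambda(f)=S_\lambda(f)-\frac\lambda2\norm f^2 .
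\]
Since $1\le t\coth t\le1+t$, the quadratic form $T_\lambda$ satisfies
\begin{equation}\label{T}
0\le T_\lambda(f)\le\frac12\int_\R|\xi|\,|\hat f|^2\,d\xi .
\end{equation}
Let
\[
\W=\set{\zeta\in\Y:0<N(\zeta)<\infty},\qquad \M=\set{\zeta\in\W:j_\zeta'(1)=0}.
\]
The set $\W$ contains every nonnegative $\zeta\in C_0^\infty(H)$ that exceeds $y$ somewhere.

\begin{lemma}\label{lem:fiber}
Let $\zeta\in\Y$, $\zeta\ne0$, with $V(\zeta)<\infty$. If $\zeta\notin\W$, then $j_\zeta$ is increasing. If $\zeta\in\W$, then $j_\zeta$ has exactly one critical point $\lambda_\zeta$, which is its maximum, and $\zeta^{\lambda_\zeta}\in\M$. For $\zeta\in\M$,
\begin{equation}\label{onM}
J(\zeta)\ge\frac K3,\qquad N\ge\frac{2K}3,
\end{equation}
and
\begin{equation}\label{quad}
j_\zeta(\lambda)\le J(\zeta)-\frac K2\,(\lambda-1)^2\quad\text{for }\lambda\in\Lambda:=[1/2,2].
\end{equation}
\end{lemma}

\begin{proof}
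Differentiation of \eqref{fiber} gives
\begin{equation}\label{jprime}
\frac{j_\zeta'(\lambda)}{\lambda^2}=\frac{2K}\lambda+\frac12\int_\R k(|\xi|/\lambda)\,|\hat f|^2\,d\xi-3V,\qquad k(t)=2t\coth t+\frac{t^2}{\sinh^2t}.
\end{equation}
We have $k(0)=3$ and
\[
k'(t)=2\coth t\,\Big(1-\frac{t^2}{\sinh^2t}\Big)>0 .
\]
Also $K>0$, because $0$ is the only constant in $\Y$. So the right side of \eqref{jprime} decreases strictly from $+\infty$ to $-3N$ as $\lambda$ increases. Together with $(\zeta^\lambda)^\mu=\zeta^{\lambda\mu}$, this proves the first two assertions.

Let $\zeta\in\M$. Then \eqref{jprime} and $k\ge3$ give $3N\ge2K$. Since $k(t)\le3t\coth t$, we also have $J(\zeta)=j_\zeta(1)-j_\zeta'(1)/3\ge K/3$. Finally, the integral in \eqref{jprime} is nonincreasing in $\lambda$. Hence $j_\zeta'(\lambda)$ has the sign of $1-\lambda$ and $|j_\zeta'(\lambda)|\ge2K\lambda\,|1-\lambda|$, which gives \eqref{quad}.
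\end{proof}

In view of the lemma, we may define
\begin{equation}\label{m}
m:=\inf_\M J=\inf_{\zeta\in\W}\,\max_{\lambda>0}\,j_\zeta(\lambda).
\end{equation}

\section{Limits of symmetrized minimizing sequences}\label{sec:limit}

Let $\Cc$ be the set of $\zeta\in\Y$ that have a representative in $H$ with the following properties:
\begin{equation}\label{mono}
\zeta\text{ is even in }x\text{ and nonincreasing in }|x|,\qquad \zeta/y\text{ is nonincreasing in }y.
\end{equation}
This class is preserved by $\zeta\mapsto\zeta^\lambda$ and by limits almost everywhere.

We use the P\'olya--Szeg\H{o} inequality in the following form (see \cite{BS}). If $w\in H^1(\R^n)$ is nonnegative and $w^*$ is its symmetric decreasing rearrangement in some of the variables, the others being fixed, then $w^*\in H^1(\R^n)$ and $\int|\nabla w^*|^2\le\int|\nabla w|^2$. By reflection, this also holds for rearrangement in $x$ on $H$, and on horizontal strips for functions vanishing on the bottom.

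\begin{lemma}\label{lem:sym}
We have $m=\inf_{\M\cap\Cc}J$.
\end{lemma}

\begin{proof}
First we show that the last infimum in \eqref{m} may be taken over Lipschitz functions with compact support. Let $\zeta\in\W$ and $t>1$. By Hardy's inequality,  $t\zeta$ is a limit of functions in $C_0^\infty(\Pi)$ in the Dirichlet norm. Taking positive parts gives nonnegative Lipschitz functions $\zeta_n$ with compact support that converge to $t\zeta$ in this norm and almost everywhere. Their traces converge to $tf$ in $H^{1/2}$. At almost every point of $D(\zeta)$ we have $\zeta_n\ge y$ for large $n$, so
\[
\liminf V(\zeta_n)\ge V(\zeta),\qquad \limsup K(\zeta_n)\le t^2K(\zeta).
\]
Let $t\searrow1$ and take a diagonal sequence. Then $\zeta_n\in\W$ for large $n$, and \eqref{fiber} and \eqref{T} give $j_{\zeta_n}(\lambda)\le j_\zeta(\lambda)+o(1)(\lambda^2+\lambda^3)$ for all $\lambda$. Since $j_\zeta(\lambda)\le C\lambda^2-N(\zeta)\lambda^3$, it follows that $\limsup\max j_{\zeta_n}\le\max j_\zeta$.

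Next we rearrange in $y$. Let $\zeta\in\W$ be Lipschitz with compact support, and fix $L>\max\set{1,\operatorname{Lip}\zeta}$. In $H$, write
\[
\zeta=yW+z,\qquad W=\min\set{\zeta/y,L},\qquad z=(\zeta-Ly)_+ .
\]
Regard $W$ as a function of $(x,Y)\in\R\times\R^3$, with $y=|Y|$. It is bounded, has compact support, and $y|\nabla W|$ is bounded, so $W\in H^1(\R^4)$. Let $W^*$ be its symmetric decreasing rearrangement in $Y$. Put
\[
\Phi(t)=\min\set{at,\ t+a-1},\qquad \Psi(t)=\min\set{a^2t^2,\ t^2+a^2-1}.
\]
For the function $yW$ we have $\rho=1$ where $W\ge1$ and $\rho=a^2$ elsewhere. Therefore, almost everywhere,
\[
\rho\,|\nabla(yW)|^2=y^2|\nabla\Phi(W)|^2+\partial_y\big(y\Psi(W)\big)-(a^2-1)\,\chi_{\set{W\ge1}},
\]
and hence
\begin{equation}\label{fourD}
2K(yW)=\int_Hy^2|\nabla\Phi(W)|^2-(a^2-1)\int_H\chi_{\set{W\ge1}} .
\end{equation}
The same formula holds for $W^*$.

The first integral in \eqref{fourD} is a constant times the Dirichlet integral of $\Phi(W)$ on $\R^4$. It does not increase under the rearrangement, since $\Phi(W)^*=\Phi(W^*)$. The measures $dy$ and $y\,dy$ correspond to multiples of $|Y|^{-2}dY$ and $|Y|^{-1}dY$. Both weights are decreasing in $|Y|$, so among subsets of $\R^3$ of given volume the centered ball has the largest measure. Thus neither the last integral in \eqref{fourD} nor $V$ decreases. As $a\ge1$,
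\[
K(yW^*)\le K(yW),\qquad V(yW^*)\ge V(yW).
\]

For each $x$, the function $\zeta-Ly$ is strictly decreasing in $y$. So the slice $\set{Y:W=L}$ is already a centered ball, possibly empty, and $W^*=W=L$ wherever $z>0$. Let $\zeta^*=yW^*+z$. It has the same trace as $\zeta$, and $\zeta^*/y$ is nonincreasing in $y$. Moreover,
\[
K(\zeta^*)-K(\zeta)=K(yW^*)-K(yW)\le0,\qquad V(\zeta^*)=V(yW^*)\ge V(\zeta).
\]
Hence $\zeta^*\in\W$ and $j_{\zeta^*}\le j_\zeta$.

Finally we rearrange in $x$. Rename $\zeta^*$ as $\zeta$; it has compact support. Let $\zeta^\sharp$ be its symmetric decreasing rearrangement in $x$. Rearrangement preserves order, so $\zeta^\sharp$ satisfies \eqref{mono}. Set $w=a\zeta-(a-1)(\zeta-y)_+$. Almost everywhere in $H$,
\[
|\nabla w|^2=\rho\,|\nabla\zeta|^2+2(a-1)\,\partial_y(\zeta-y)_++(a^2-1)\,\chi_{D(\zeta)},
\]
so that
\[
2K(\zeta)=\int_H|\nabla w|^2+2(a-1)\int_\R f\,dx-(a^2-1)\,|D(\zeta)| .
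\]
For fixed $y$, $w$ is an increasing function of $\zeta$ that vanishes at $0$. Thus passing to $\zeta^\sharp$ replaces $w$ by $w^\sharp$. It also replaces $f$ by $f^\sharp$, because rearrangement is continuous in $L^2(\R)$. It does not change $|D|$, $V$, $\int f$ or $\norm f$. So $K(\zeta^\sharp)\le K(\zeta)$ and $N(\zeta^\sharp)=N(\zeta)$. Rearranging the harmonic extension of $f$ to a strip gives $S_\lambda(f^\sharp)\le S_\lambda(f)$ for every $\lambda$. Therefore $\zeta^\sharp\in\W\cap\Cc$ and $j_{\zeta^\sharp}\le j_\zeta$. A dilation brings $\zeta^\sharp$ into $\M\cap\Cc$.
\end{proof}

For $\zeta\in\Cc$ we have $D(\zeta)=\set{0<y<\eta(x)}$ up to a null set, where $\eta\ge0$ is even and nonincreasing in $|x|$. We take $\eta$ to be right continuous on $[0,\infty)$, so that it is lower semicontinuous, and write $\eta_0=\eta(0)$. Then
\begin{equation}\label{Neta}
2N(\zeta)=\int_\R(\gamma\eta^2-f^2)\,dx .
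\end{equation}

\begin{lemma}\label{lem:bounds}
Let $\zeta\in\Cc$ and $e(x)=\int_0^\infty\zeta_y^2\,dy$. Then $\eta_0$ and $V(\zeta)$ are finite, and
\begin{equation}\label{pointwise}
\gamma\eta^2\le\frac{1+\gamma}2\,f^2+C\eta\,e\quad\text{a.e.}
\end{equation}
If $\zeta\in\M\cap\Cc$, then
\begin{equation}\label{bounds}
K\ge1/C,\qquad \eta_0^2\le CK,\qquad \norm f^2\le CK^{3/2}.
\end{equation}
The constants depend only on a positive lower bound for $1-\gamma$.
\end{lemma}

\begin{proof}
Since $\rho\ge1$, we have $\int_H|\nabla\zeta|^2\le2K$ and $\norm{\zeta(\cdot,y)}\le\norm f+\sqrt{2Ky}$. For almost every $y\in(0,\eta_0)$,
\[
y^2\le\sup_x\zeta(x,y)^2\le\norm{\zeta(\cdot,y)}\,\norm{\zeta_x(\cdot,y)} .
\]
Integrating over $(0,t)$, for any finite $t\le\eta_0$, we get
\begin{equation}\label{height}
t^3\le3\norm f\sqrt{2Kt}+6Kt .
\end{equation}
So $\eta_0<\infty$. For almost every $x$ with $\eta(x)>0$,
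\[
\eta(x)=\zeta(x,\eta(x))\le f(x)+\sqrt{\eta(x)\,e(x)} .
\]
Squaring and using Young's inequality gives \eqref{pointwise}, and hence $V<\infty$.

If $\zeta\in\M$, then \eqref{onM}, \eqref{Neta} and \eqref{pointwise} give
\[
K+\norm f^2\le C\eta_0K .
\]
In particular $\eta_0\ge1/C$. Inserting the bound for $\norm f$ in \eqref{height}, with $t=\eta_0$, gives $\eta_0^2\le CK$. The rest of \eqref{bounds} follows.
\end{proof}

\begin{proposition}\label{prop:exist}
We have $m>0$, and there is $\zeta\in\M\cap\Cc$ with $J(\zeta)=m$.
\end{proposition}

\begin{proof}
Take $\zeta_n\in\M\cap\Cc$ with $J(\zeta_n)\to m$, and let $f_n$ and $\eta_n$ be the associated functions. By \eqref{onM} and Lemma \ref{lem:bounds}, $m>0$ and $N(\zeta_n)\ge1/C$, while $K(\zeta_n)$, $\norm{f_n}$, $\norm{\eta_n}$ and $\eta_n(0)$ are bounded. Along a subsequence, $\zeta_n\to\zeta\in\Cc$ almost everywhere, $\nabla\zeta_n\rightharpoonup\nabla\zeta$ in $L^2(H)$, and $f_n\rightharpoonup f$ in $H^{1/2}$.

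The set $\set{\zeta<y}$ is exhausted, up to a null set, by increasing measurable sets on each of which $\zeta_n<y$ for all large $n$. Since
\[
2K(\zeta_n)=\int_H|\nabla\zeta_n|^2+(a^2-1)\int_{\set{\zeta_n<y}}|\nabla\zeta_n|^2,
\]
it follows that $K(\zeta)\le\liminf K(\zeta_n)$. By \eqref{T}, also $T_\lambda(f)\le\liminf T_\lambda(f_n)$.

Monotonicity gives $\eta_n(x)\le C|x|^{-1/2}$. Hence, by \eqref{pointwise},
\[
\int_{|x|>R}(\gamma\eta_n^2-f_n^2)\,dx\le CR^{-1/2}.
\]
The heights $\eta_n$ are uniformly bounded, and $\limsup\chi_{D(\zeta_n)}\le\chi_{D(\zeta)}$ almost everywhere. So Fatou's lemma and weak lower semicontinuity give
\[
\limsup_{n\to\infty}\int_{|x|<R}(\gamma\eta_n^2-f_n^2)\,dx\le\int_{|x|<R}(\gamma\eta^2-f^2)\,dx .
\]
Letting $R\to\infty$, we find $N(\zeta)\ge\limsup N(\zeta_n)>0$. Thus $\zeta\in\W$. By \eqref{fiber},
\[
j_\zeta(\lambda)\le\liminf j_{\zeta_n}(\lambda)\le m\quad\text{for every }\lambda>0,
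\]
so $\zeta^{\lambda_\zeta}$ is the required minimizer.
\end{proof}

\section{Local comparisons and nondegeneracy}\label{sec:nondeg}

From now on $\zeta$ is the minimizer of Proposition \ref{prop:exist} and $u=y-\zeta$. The next lemma is our form of the projection argument of \cite{JP}. The competitors need not belong to $\Cc$.

\begin{lemma}\label{lem:proj}
There are $\delta_0,C>0$ with the following property. If $v\in\Y$, $V(v)<\infty$, and $d=j_v-j_\zeta$ satisfies $|d|\le\delta_0$ on $\Lambda$, then
\[
\max_\Lambda d\ge0,\qquad d(1)\ge-C\max_\Lambda|d'|^2 .
\]
\end{lemma}

\begin{proof}
Let $\kappa=K(\zeta)/2$ and $\delta_0=\kappa/10$. By \eqref{quad}, $j_v(1)$ exceeds both $j_v(1/2)$ and $j_v(2)$. So Lemma \ref{lem:fiber} shows that $v\in\W$ and $\lambda_v\in\Lambda$. By \eqref{m} and \eqref{quad},
\[
m\le j_v(\lambda_v)\le m-\kappa(\lambda_v-1)^2+d(\lambda_v).
\]
Hence
\[
\kappa(\lambda_v-1)^2\le d(\lambda_v)\le d(1)+|\lambda_v-1|\max_\Lambda|d'|,
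\]
and both inequalities follow, with $C=1/(4\kappa)$.
\end{proof}

Let $\Omega^-=\set{(x,y):-1<y<\eta(x)}$. This set is open and connected.

\begin{lemma}\label{lem:thin}
The function $u$ is negative and harmonic in $\Omega^-$, and $\eta>0$ on $\R$.
\end{lemma}

\begin{proof}
Let $0\le\varphi\in C_0^\infty(\Omega^-)$, let $t>0$, and let $v$ be the restriction of $\zeta+t\varphi$ to $H$. Then $D(v)=D(\zeta)$, so $d$ and $d'$ are $O(t)$ on $\Lambda$. By the minimum property of $S_1$,
\[
d(1)\le t\int_{\Omega^-}\nabla\zeta\cdot\nabla\varphi+Ct^2 .
\]
Lemma \ref{lem:proj} gives $d(1)\ge-Ct^2$ for small $t$, so the integral is nonnegative. Thus $u$ is subharmonic in $\Omega^-$. It is nonpositive and equals $-1$ on $y=-1$. By the strong maximum principle and upper semicontinuity, it has a negative upper bound on each compact subset of $\Omega^-$. Consequently $D(v)=D(\zeta)$ for small negative $t$ as well, and the same argument shows that $u$ is harmonic. In particular $f(x)>0$ wherever $\eta(x)>0$. Since $V(\zeta)>0$, we conclude that $f\ne0$.

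Suppose that $\eta=0$ on $(R,\infty)$. Then $\zeta<y$ for $x>R$, $y>0$, and so $f=0$ on $(R,\infty)$. Take $0\le\varphi\in C_0^\infty(\set{x>R})$ with $\varphi_0:=\varphi(\cdot,0)\ne0$, and let $v=\max\set{\zeta,t\varphi}$ in $H$. Its trace is $f+t\varphi_0$, and
\[
K(v)\le K(\zeta)+Ct^2,\qquad V(v)\ge V(\zeta).
\]
Also $K(v)\to K(\zeta)$ and $V(v)\to V(\zeta)$ as $t\searrow0$. If $\phi_\lambda$ is the harmonic function that realizes $S_\lambda(f)$, then
\[
S_\lambda(f+t\varphi_0)=S_\lambda(f)+t\int_\R\varphi_0\,\partial_y\phi_\lambda(x,0)\,dx+t^2S_\lambda(\varphi_0).
\]
The function $\phi_\lambda$ is positive in its strip and vanishes on $(R,\infty)\times\set0$. By Hopf's lemma the integral is negative, and it depends continuously on $\lambda$. So for small $t$ we have $-\delta_0\le d<0$ on $\Lambda$, contrary to Lemma \ref{lem:proj}.
\end{proof}

To study the interface, write $u_\pm=\max\set{\pm u,0}$ and put
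\[
\psi=au_+-u_-,\qquad Q(y)=a^2-1+2\gamma y,\qquad I_B(\psi)=\int_B\Big(|\nabla\psi|^2+Q\,\chi_{\set{\psi>0}}\Big).
\]
Note that $Q>0$ in $H$.

\begin{lemma}\label{lem:almost}
For each compact set $G\subset H$ there are $r_0,C>0$ such that
\begin{equation}\label{almost}
I_B(\psi)\le I_B(\tilde\psi)+C\,\big|\set{\psi>0}\mathbin\triangle\{\tilde\psi>0\}\big|^2
\end{equation}
for every disc $B\subset G$ of radius $r\le r_0$ and every $\tilde\psi\in\psi+H_0^1(B)$. The function $\psi$ is locally Lipschitz in $H$ and harmonic in $\set{\psi>0}$.
\end{lemma}

\begin{proof}
Almost everywhere in $H$,
\[
\rho\,|\nabla\zeta|^2-2\gamma y\,\chi_{D(\zeta)}=|\nabla\psi|^2+Q\,\chi_{\set{\psi>0}}-2\,\partial_y(a^2u_+-u_-)+1-2\gamma y .
\]
The same identity holds for $\tilde\psi$, $\tilde u=\tilde\psi_+/a-\tilde\psi_-$ and $\tilde\zeta=y-\tilde u$. Let $v=\tilde\zeta_+\in\Y$. Taking the positive part does not change $D$ and does not increase $K$. So, with $K_1=K(v)-K(\zeta)$ and $V_1=V(v)-V(\zeta)$,
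\[
2(K_1-V_1)\le I_B(\tilde\psi)-I_B(\psi),\qquad d(\lambda)=\lambda^2K_1-\lambda^3V_1 .
\]
If $\sigma$ is the measure of the symmetric difference in \eqref{almost}, then $|V_1|\le C\sigma\le Cr^2$. We may assume that $K_1<V_1$. Since $K_1\ge-\frac{a^2}2\int_B|\nabla\zeta|^2$, Lemma \ref{lem:proj} applies when $r_0$ is small. Its first conclusion gives $K_1\ge-2|V_1|$, whence $|d'|\le C\sigma$ on $\Lambda$. Its second conclusion now gives $K_1-V_1\ge-C\sigma^2$, which proves \eqref{almost}.

We have $\sigma\le\pi r^2$ and $\sigma\min_GQ\le I_B(\psi)+I_B(\tilde\psi)$. So \eqref{almost} implies that $I_B(\psi)\le(1+Cr^2)\,I_B(\tilde\psi)$ for small $r$. The Lipschitz bound then comes from Proposition \ref{prop:DT} below. Small smooth variations supported in the open set $\set{\psi>0}$ have $\sigma=0$, so $\psi$ is harmonic there.
\end{proof}

\begin{proposition}[David and Toro \cite{DT}]\label{prop:DT}
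Let $Q$ be bounded and nonnegative on a bounded domain $U$, let $\psi\in H^1(U)$, and let $C>0$ and $0<\alpha\le1$. Suppose that $I_B(\psi)\le(1+Cr^\alpha)\,I_B(\tilde\psi)$ whenever $B$ is a ball of radius $r$ with $\overline B\subset U$ and $\tilde\psi-\psi\in H^1_0(B)$. Then $\psi$ is locally Lipschitz in $U$.
\end{proposition}

Thus $u$ is continuous in $\Pi$, and \eqref{mono} holds at every point of $H$. The interior of $\set{u\le0}$ is $\Omega^-$. By Lemma \ref{lem:thin}, the free boundary
\[
\Gamma:=\partial\set{u>0}
\]
lies in $H$.

\begin{proposition}\label{prop:nondeg}
For each compact set $G\subset H$ there are $s_0,c_1>0$ such that, if $(x,y)\in G\cap\overline{\set{\psi>0}}$, $\pm x\ge0$ and $0<s\le s_0$, then
\[
\psi(x\pm s,\,y+s)\ge c_1s .
\]
\end{proposition}

\begin{proof}
By symmetry we may assume that $x\ge0$ and the sign is $+$. By \eqref{mono}, $\psi>0$ in the quadrant $(x,\infty)\times(y,\infty)$. This quadrant contains $B_s(X)$, where $X=(x+s,y+s)$. Harnack's inequality gives $\psi\le M:=C\psi(X)$ in $B_{2s/3}(X)$.

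We use the competitor from \cite{JP}. Let $\varphi$ be a cutoff with $0\le\varphi\le1$, $\varphi=0$ in $B_{s/3}(X)$, $\varphi=1$ outside $B_{2s/3}(X)$, and $|\nabla\varphi|\le C/s$. Take $\tilde\psi=\min\set{\psi,M\varphi}$ in $B_{2s/3}(X)$. The Dirichlet integral increases by at most $CM^2$, while $B_{s/3}(X)$ leaves the positivity set. Apply \eqref{almost} on a compact neighborhood $G'\subset H$ of $G$. We obtain
\[
\frac{\pi s^2}9\,\min_{G'}Q\le C\psi(X)^2+Cs^4,
\]
which proves the claim for small $s$.
\end{proof}

\section{The minimizer is a classical solution}\label{sec:classical}

For $P=(x_0,y_0)\in\Gamma$, let $\psi_r(X)=\psi(P+rX)/r$. A blow-up at $P$ is a locally uniform limit of $\psi_r$ along a sequence $r\to0$. Blow-ups exist along a subsequence of any such sequence, because $\psi$ is Lipschitz.

\begin{lemma}\label{lem:blowup}
Every blow-up at $P$ has the form $\alpha(X\cdot\nu)_+-\beta(X\cdot\nu)_-$, where $|\nu|=1$, $\alpha>0$, $\beta\ge0$ and $\alpha^2-\beta^2=Q(y_0)$.
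\end{lemma}

\begin{proof}
Move $P$ to the origin, and let $I^0$ be the functional $I$ with $Q$ replaced by $Q_0=Q(y_0)$. By \eqref{almost},
\begin{equation}\label{frozen}
I^0_{B_r}(\psi)\le I^0_{B_r}(\tilde\psi)+Cr^3 .
\end{equation}
Following Weiss \cite{Weiss}, take for $\tilde\psi$ the extension of $\psi|_{\partial B_r}$ that is homogeneous of degree one. This gives, for almost every small $r$,
\[
I^0_{B_r}(\psi)\le\frac r2\int_{\partial B_r}\Big(|\nabla\psi|^2-(\partial_r\psi)^2+\frac{\psi^2}{r^2}+Q_0\chi_{\set{\psi>0}}\Big)+Cr^3,
\]
and therefore
\[
\frac d{dr}\Big(\frac1{r^2}I^0_{B_r}(\psi)-\frac1{r^3}\int_{\partial B_r}\psi^2\Big)\ge\frac1{r^2}\int_{\partial B_r}\Big(\partial_r\psi-\frac\psi r\Big)^2-C .
\]
The expression being differentiated is bounded. Hence $|X|^{-4}(X\cdot\nabla\psi-\psi)^2$ is integrable near $0$. Its integral is scale invariant, so every blow-up $\psi_0$ is homogeneous of degree one.

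Next, $\psi_0$ minimizes $I^0$. Let $w-\psi_0\in H^1$ be supported in $B_{R-\delta}$, and let $\omega\in C_0^\infty(B_R)$ satisfy $0\le\omega\le1$ and $\omega=1$ on $B_{R-\delta}$. Compare $\psi_r$ with $\omega w+(1-\omega)\psi_r$ in the rescaled form of \eqref{frozen}. In the annulus $B_R\setminus B_{R-\delta}$, the gradient of the competitor is at most $C+o(1)$, with $C$ independent of $\delta$. By lower semicontinuity, $I^0_{B_R}(\psi_0)\le I^0_{B_R}(w)+CR\delta$. Now let $\delta\to0$.

The function $\psi_0$ is harmonic where it is nonzero. By homogeneity, each component of $\set{\psi_0\ne0}$ is a half-plane on which $\psi_0$ is linear. By Proposition \ref{prop:nondeg}, $\psi_0$ is positive somewhere. So it has the stated form with $\alpha>0$ and $\beta\in\R$. If $\beta<0$, then $\psi_0>0$ almost everywhere, and harmonic replacement in $B_1$ would lower $I^0$. Hence $\beta\ge0$. Finally, the first variation of $I^0$ along the flow of a compactly supported vector field $\xi$ is, up to sign,
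\[
(\alpha^2-\beta^2-Q_0)\int_{\set{X\cdot\nu=0}}\xi\cdot\nu,
\]
and it must vanish.
\end{proof}

Consider the problem
\begin{equation}\label{model}
\Delta w=F\ \text{ in }\set{w>0}\cup\set{w\le0}^\circ,\qquad |\nabla w^+|^2-|\nabla w^-|^2=1\ \text{ on }\partial\set{w>0}.
\end{equation}
The second condition holds in the viscosity sense if $|\nabla\varphi^+|^2-|\nabla\varphi^-|^2\le1$ (respectively $\ge1$) at each common free boundary point where $\varphi$ touches $w$ from below (respectively above). The test functions $\varphi$ have a $C^2$ free boundary and are $C^2$ up to it from both sides.

\begin{proposition}[De Silva, Ferrari and Salsa \cite{DFS1,DFS2}]\label{prop:DFS}
Let $w$ be a Lipschitz viscosity solution of \eqref{model} in $B_1$, with $0\in\partial\set{w>0}$ and with $F$ bounded and continuous in each phase. There are $\delta,\mu>0$, depending only on the dimension and on bounds for $\operatorname{Lip}w$ and $\sup|F|$, with the following property. If, for some unit vector $\nu$,
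\begin{equation}\label{flat}
w\le0\ \text{ in }B_1\cap\set{X\cdot\nu\le-\delta},\qquad w>0\ \text{ in }B_1\cap\set{X\cdot\nu>\delta},
\end{equation}
then the free boundary is a $C^{1,\mu}$ graph in $B_{1/2}$, with norm controlled by the same quantities. If in addition $F$ is H\"older continuous up to the boundary in each phase, then the free boundary is locally $C^{2,\mu'}$ there, for some $\mu'>0$.
\end{proposition}

\begin{lemma}\label{lem:smooth}
Near each of its points, $\Gamma$ is a real analytic curve separating $\set{u>0}$ from $\Omega^-$. The function $u$ is smooth up to $\Gamma$ from both sides, $\nabla u^\pm\ne0$, and
\begin{equation}\label{bern}
a^2|\nabla u^+|^2-|\nabla u^-|^2=Q(y)\quad\text{on }\Gamma .
\end{equation}
\end{lemma}

\begin{proof}
Near $P\in\Gamma$, let $w=Q^{-1/2}\psi$. By Lemmas \ref{lem:thin} and \ref{lem:almost}, $w$ is Lipschitz and satisfies the equation in \eqref{model} with
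\[
F=2\nabla\psi\cdot\nabla Q^{-1/2}+\psi\,\Delta Q^{-1/2},
\]
which is bounded and continuous in each phase. The blow-ups of $w$ are as in Lemma \ref{lem:blowup}, with $\alpha^2-\beta^2=1$.

Suppose that a test function with slopes $\alpha',\beta'$ touches $w$ from below at a free boundary point. We may assume that $\alpha'>0$. Blowing up both functions shows that their normals agree, and that $\alpha'\le\alpha$ and $\beta'\ge\beta$. Touching from above gives the reverse inequalities. So $w$ is a viscosity solution of \eqref{model}.

Let $\psi_r$ converge along a sequence to a blow-up at $P$ with normal $\nu$, and fix $\delta\in(0,1)$. By uniform convergence, $\psi_r$ satisfies the second condition in \eqref{flat} for small $r$. Suppose that $\psi_r(X)>0$ for some $X\in B_1$ with $X\cdot\nu\le-\delta$. Proposition \ref{prop:nondeg}, with $s=\delta r/2$, gives a point of $B_2\cap\set{X\cdot\nu<0}$ at which $\psi_r\ge c_1\delta/2$. This is impossible for small $r$, so the first condition holds too.

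Proposition \ref{prop:DFS} now applies to a rescaling of $w$, and $\Gamma$ is $C^{1,\mu}$ near $P$. By Schauder estimates, $u$ is $C^{1,\mu}$ up to $\Gamma$ from both sides. Hopf's lemma gives $\nabla u^\pm\ne0$, and Lemma \ref{lem:blowup} gives \eqref{bern}. Moreover $F$ is now H\"older continuous in each phase, so $\Gamma$ and $u^\pm$ are $C^{2,\mu'}$. A $C^2$ solution of this two-phase problem, with nonzero gradients on both sides and analytic $Q$, has an analytic free boundary by the theorem of Kinderlehrer, Nirenberg and Spruck \cite{KNS}.
\end{proof}

\begin{lemma}\label{lem:graph}
The free boundary $\Gamma$ is the graph of $\eta$. The function $\eta$ is real analytic, and $\eta'<0$ on $(0,\infty)$.
\end{lemma}

\begin{proof}
By \eqref{mono}, $p:=yu_y-u=y^2\partial_y(u/y)\ge0$ on both sides of $\Gamma$ in $H$. Suppose that $\Gamma$ has a vertical tangent at $P=(x_0,y_0)$. After a reflection in $x$, we may assume that $u_x^\pm(P)>0$. Since $p^\pm(P)=0$, we have $p_x^+(P)\ge0\ge p_x^-(P)$. That is,
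\[
y_0u_{xy}^+\ge u_x^+,\qquad y_0u_{xy}^-\le u_x^-\qquad\text{at }P .
\]
Differentiating \eqref{bern} along $\Gamma$ at $P$, we obtain
\[
\gamma y_0=y_0\big(a^2u_x^+u_{xy}^+-u_x^-u_{xy}^-\big)\ge a^2(u_x^+)^2-(u_x^-)^2=Q(y_0)\ge2\gamma y_0,
\]
which is false. So there are no vertical tangents, and $p\ge0$ gives $u_y^\pm>0$ on $\Gamma$.

By Lemma \ref{lem:smooth}, $\set{u\le0}$ is the closure of $\Omega^-$ in $\Pi$. Hence $u>0$ for $y>\eta_0$. Each vertical line therefore meets $\Gamma$ exactly once, and $\Gamma$ is the graph of the analytic function $\eta$.

For $x>0$ we have $u_x\ge0$ and $\eta'\le0$. Suppose that $\eta'(x_0)=0$ with $x_0>0$, so that $u_x^\pm=0$ at $P=(x_0,\eta(x_0))$. The harmonic function $u_x$ does not vanish identically in either phase, because $\eta$ is positive and square integrable, and so is not constant. Hopf's lemma gives $u_{xy}^+(P)>0>u_{xy}^-(P)$. But differentiating \eqref{bern} along $\Gamma$ gives $a^2u_y^+u_{xy}^+-u_y^-u_{xy}^-=0$ at $P$, a contradiction.
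\end{proof}

\section{Proof of the main theorem and further questions}\label{sec:final}

\begin{proof}[Proof of Theorem \ref{main}]
a) We adapt the classical argument for surface waves (Starr \cite{Starr}, McLeod \cite{McLeod}). Let $(\eta,u)$ be any solitary wave with $\eta\ge0$, and let $\zeta=y-u$. Write $\Omega^-$ for the region below $\Gamma$, and in this argument put $\rho=1$ in $\Omega^-$ and $\rho=a^2$ above $\Gamma$. Poincar\'e's inequality gives $\zeta\in L^2(\Omega^-)$. The field
\[
Z=\Big(u_xu_y,\ \tfrac12(u_y^2-u_x^2-1)\Big)
\]
is divergence free on each side of $\Gamma$, and $|Z|\le|\nabla\zeta|+|\nabla\zeta|^2$. Its upward flux through $\Gamma$ is $\frac12(|\nabla u^\pm|^2-1)\,dx$.

Let $\omega=\theta(x/R)\,\theta(y/R)$, where $\theta\in C_0^\infty(\R)$, $0\le\theta\le1$, and $\theta=1$ on $[-1,1]$. The gradient of $\omega$ is bounded in $L^2$, is $O(1/R)$, and vanishes on $[-R,R]^2$. So $\int_\Pi\rho\,Z\cdot\nabla\omega\to0$ as $R\to\infty$. The divergence theorem and \eqref{problem} then give
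\[
\gamma\int_\R\omega\eta\,dx=\int_{\set{y=-1}}\omega\Big(\zeta_y-\frac12\zeta_y^2\Big)dx+o(1).
\]
Here $R$ is so large that $\omega$ depends only on $x$ in $\Omega^-$. Next, integrate $\operatorname{div}(\omega u\nabla\zeta)$ over $\Omega^-$. Since $\nabla u\cdot\nabla\zeta=\zeta_y-|\nabla\zeta|^2$ and $\int_{\Omega^-}|u\,\omega_x\zeta_x|=O(R^{-1/2})$, we get
\[
\int_{\set{y=-1}}\omega\zeta_y\,dx=\int_\R\omega\eta\,dx-\int_{\Omega^-}\omega\,|\nabla\zeta|^2+o(1).
\]
The two identities combine to
\[
(1-\gamma)\int_\R\omega\eta\,dx=\int_{\Omega^-}\omega\,|\nabla\zeta|^2+\frac12\int_{\set{y=-1}}\omega\zeta_y^2\,dx+o(1).
\]
Since $\zeta=\eta\not\equiv0$ on $\Gamma$ and $\zeta=0$ on the lid, the right side is positive for large $R$. Hence $\gamma<1$.

b) Let $\zeta$ be the minimizer of Proposition \ref{prop:exist} and $u=y-\zeta$. By Lemmas \ref{lem:thin}, \ref{lem:almost}, \ref{lem:smooth} and \ref{lem:graph}, the pair $(\eta,u)$ solves \eqref{problem} and $\eta$ has the stated properties. We have $\nabla\zeta\in L^2(\Pi)$ by construction. Also $\eta\to0$ at infinity, since $\eta$ is square integrable and monotone in $|x|$.

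c) Extend $(\zeta-\eta_0)_+$ by zero to the plane. It is subharmonic and has finite Dirichlet integral. Testing with logarithmic cutoffs shows that it is harmonic, and so it is zero. Thus $0\le\zeta\le\eta_0$. In particular $u\ge y-\eta_0$, with equality at the crest $P=(0,\eta_0)$, and hence $u_y^+(P)\ge1$.

In $\Omega^-$, the maximum principle for bounded harmonic functions gives $u\ge(y-\eta_0)/(1+\eta_0)$, again with equality at $P$. So $0<u_y^-(P)\le1/(1+\eta_0)$. By \eqref{problem},
\[
2\gamma\eta_0\ge1-\frac1{(1+\eta_0)^2}>\frac{\eta_0}{1+\eta_0},
\]
which is the lower bound.

For the upper bound, fix a nonnegative $v\in C_0^\infty(H)$ that exceeds $y$ somewhere. Then $j_v(\lambda)=C_1\lambda^2-C_2\gamma\lambda^3$, with $C_1,C_2>0$ independent of $\gamma$. So $m\le C/\gamma^2$. For $\gamma\le1/2$, \eqref{bounds} and \eqref{onM} give $\eta_0^2\le CK(\zeta)\le3Cm$, with $C$ independent of $\gamma$.

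d) For $P\in\Gamma$, the disc $B_1(P)$ lies in $\Pi$. By the monotonicity formula of \cite{ACF},
\[
r^{-4}\int_{B_r(P)}|\nabla\psi_+|^2\int_{B_r(P)}|\nabla\psi_-|^2
\]
is nondecreasing for $0<r\le1$. Since $\nabla\zeta\in L^2(\Pi)$, letting $r\to0$ bounds $|\nabla u^+(P)|\,|\nabla u^-(P)|$ uniformly in $P$. Together with \eqref{bern}, this gives $|\nabla\zeta|\le L$ on both sides of $\Gamma$, for some $L$. Reflect $\zeta$ oddly across $y=-1$. Then $(|\nabla\zeta|-L)_+$ is subharmonic and square integrable in the plane, so it vanishes. Thus $\psi$ is Lipschitz in $\Pi$.

As $a>1$, there is $r\in(0,1)$ such that $Q\ge(a^2-1)/2$ for $y>-r$. Rescale $w=Q^{-1/2}\psi$ from $B_r(P)$ to $B_1$. The resulting functions solve \eqref{model} with bounds independent of $P\in\Gamma$. Because $\eta\to0$, they satisfy \eqref{flat} with $\nu=(0,1)$ when $|P|$ is large. By Proposition \ref{prop:DFS}, $\Gamma$ is uniformly $C^{1,\mu}$. So $\nabla\zeta$ is uniformly continuous on each side of $\Gamma$. Being square integrable, it tends to zero at infinity, and so does $\eta'=-u_x/u_y$.
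\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Apply Theorem \ref{main} with $\gamma=c_0^2/c^2$, and with $a^2=\rho_2/\rho_1$ or $a=1$. In physical units, the amplitude of the wave exceeds $h\,\big(c^2/(2c_0^2)-1\big)$.
\end{proof}

Our argument does not cover $a<1$, which describes a heavy layer at the bottom of a deep light fluid. Lower semicontinuity, the rearrangement and the positivity of $Q$ all use $a\ge1$. Some restriction is needed, since $a=0$ gives the classical surface solitary wave, whose speed is bounded \cite{Starr}. We also do not know whether the minimizer is unique up to translation, or whether the waves depend continuously on the speed. It would be interesting to describe the limit of the rescaled profiles $\gamma\,\eta(x/\gamma)$ as $\gamma\to0$.

\end{document}
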